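# Non-Gaussian Ensembles Enlarge the Han–Kobayashi Region

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper concerns the two-user Gaussian interference channel with weak interference. It is shown that the Han–Kobayashi region with Gaussian inputs is in general not the capacity region, even with arbitrary power splitting, time sharing and power control. For every pair of nonzero weak cross gains, there are powers at which a single-letter ensemble built from two opposite Hermite perturbations achieves a rate pair outside that region. If the cross gains have a common modulus above 0.2956, Gaussian ensembles also miss the sum capacity, and an explicit asymptotic lower bound on their loss is given. The examples have large and unequal powers.

## I. Introduction

On the channel $Y=X+Z$ with second moment constraints, the Gaussian law is both the best input against Gaussian noise and the worst noise against a Gaussian input. In a network, one user's input is another user's noise, and these two facts pull in opposite directions. Abbe and Zheng [1] call this a competitive situation and analyze it with Hermite polynomials. For the symmetric interference channel (IC) above a threshold on the cross gain, they show that perturbing the two inputs along $H_3$ and $-H_3$ improves on iid Gaussian inputs when interference is treated as noise.

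That benchmark is only one Gaussian scheme, and [1] notes that Gaussian time sharing overtakes it at a smaller threshold. Here the benchmark is the whole Gaussian Han–Kobayashi (HK) region.

### A. Competitive Situations in the HK Scheme

The HK scheme [2] with Gaussian inputs achieves the capacity region under strong interference [2], [5] and the sum capacity under noisy interference [6]. It is always within half a bit per real dimension of capacity [7]. Nair and Ng [8] proved that correlated Gaussian inputs over several channel uses do not enlarge it. Dytso, Tuninetti and Devroye [9] showed that partly discrete inputs, with interference treated as noise, are approximately optimal.

The closest work is that of Liu [10] on the Z-interference channel. He showed that non-Gaussian inputs improve the HK region when the powers are held constant. He also showed that, once power control is allowed, the Gaussian optimizers of that channel are stable under his perturbations. To our knowledge, no scalar two-user Gaussian IC was known on which the Gaussian HK region with power control can be exceeded. The preprints [11] assert that this region is the capacity region of the weak IC. Our theorems contradict that assertion.

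### B. Hiding a Perturbation

Power control is the obstacle, because varying a variance over time usually gains more than perturbing a higher moment. We use a regime where this order is reversed. User 2 is much weaker than user 1, with power ratio $\varepsilon$, and both receivers decode a strong Gaussian layer of user 1. Varying the power of user 2 then costs order $\varepsilon^2$ in sum rate. A perturbation along $H_k$ placed under the Gaussian layer costs only order $\varepsilon^k$. The gain at stake is of order $1/P_2$, where $P_2$ is the power of user 2. When
$$\varepsilon^k\ll 1/P_2\ll\varepsilon^2,$$
the perturbation is affordable and power control is not.

## II. Problem Statement

### A. The HK Region

The channel is
$$Y_1=X_1+aX_2+Z_1,\qquad Y_2=bX_1+X_2+Z_2,$$
with standard Gaussian noises, average powers $P_1,P_2$, and $0<|a|,|b|<1$. Put $\alpha=a^2$, $\beta=b^2$ and $\gamma=\alpha\beta$. Logarithms are natural.

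An *ensemble* consists of a finite-valued $Q$ and pairs $(U_1,X_1)$, $(U_2,X_2)$ that are independent given $Q$, with $\mathbb E X_i^2\le P_i$. The HK theorem, in the form of [3] and [4, Thm. 6.4], states that a nonnegative pair $(R_1,R_2)$ lies in the capacity region if, for some ensemble and for both $(i,j)=(1,2)$ and $(2,1)$,
$$
\begin{aligned}
R_i&\le I(X_i;Y_i|U_j,Q),\\
R_1+R_2&\le I(X_i,U_j;Y_i|Q)+I(X_j;Y_j|U_1,U_2,Q),\\
R_1+R_2&\le I(X_1,U_2;Y_1|U_1,Q)+I(X_2,U_1;Y_2|U_2,Q),\\
2R_i+R_j&\le I(X_i,U_j;Y_i|Q)+I(X_i;Y_i|U_1,U_2,Q)+I(X_j,U_i;Y_j|U_j,Q).
\end{aligned}\tag{1}
$$
Let $\mathcal R_{HK}$ be the closure of the set of these pairs.

An ensemble is *Gaussian* if, given $Q$, we have $X_i=U_i+V_i$ with independent centered Gaussians $U_i,V_i$ of variances $p_i-q_i$ and $q_i$. Here $0\le q_i\le p_i$ are arbitrary functions of $Q$ with $\mathbb E p_i\le P_i$. Let $\mathcal R_G$ be the closed region obtained from Gaussian ensembles. Let $C_{HK}$ and $C_G$ be the largest sum rates in the two regions. We ask whether $\mathcal R_G=\mathcal R_{HK}$, and whether $C_G=C_{HK}$.

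### B. Coordinates for Gaussian Ensembles

For a Gaussian ensemble, define the following functions of $Q$:
$$x=\frac1{1+\beta q_1},\qquad y=\frac1{1+\alpha q_2},\qquad s_1=1+p_1+\alpha p_2,\qquad s_2=p_1+\frac{1+p_2}\beta,$$
$$F=y+\frac{x(1-y)}\alpha,\qquad G=y(1-x)+\beta x .$$
Direct evaluation gives
$$
\begin{aligned}
2I(X_1,U_2;Y_1|Q)&=\mathbb E\log(s_1y), &2I(X_2,U_1;Y_2|Q)&=\mathbb E\log(\beta s_2x),\\
2I(X_1;Y_1|U_1,U_2,Q)&=\mathbb E\log\tfrac{G}{\beta x}, &2I(X_2;Y_2|U_1,U_2,Q)&=\mathbb E\log\tfrac Fy,\\
2I(X_1,U_2;Y_1|U_1,Q)&=\mathbb E\log((1+q_1+\alpha p_2)y), &2I(X_2,U_1;Y_2|U_2,Q)&=\mathbb E\log((\beta s_2-p_2+q_2)x).
\end{aligned}
$$
Since $\beta x(1+q_1+\alpha p_2)\le1+\gamma xp_2$ and $\log(1-u)\le -u$, the inequalities (1) imply
$$2(R_1+R_2)\le\min\{\mathbb E\log(s_1F),\ \mathbb E\log(s_2G)\},\tag2$$
$$2(R_1+R_2)\le\mathbb E\Big[\log s_2+\log\big((1+\gamma xp_2)y\big)-\frac{p_2-q_2}{\beta s_2}\Big],\tag3$$
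$$2(R_1+2R_2)\le\mathbb E\log\big(s_2F\,(1+\gamma xp_2)\big).\tag4$$

On $[0,1]^2$ we have $G\le1-(1-\beta)x$ and $F\le1/\alpha$, and $F\le1$ when $x\le\alpha$. On $[\alpha,1]\times[0,1]$ we have $F\ge1$ and $\gamma\le G<1$. We can therefore define $\kappa\in(0,\infty)$ by
$$\frac1\kappa=\max_{[\alpha,1]\times[0,1]}\frac{\log F}{\log(1/G)},$$
the maximum being positive because $F(1,0)=1/\alpha$. Let $(x_*,y_*)$ be a maximizer and put $\varphi=\log(1/G)-\kappa\log F$. Then
$$\varphi\ge0,\qquad\varphi(x_*,y_*)=0,\qquad\varphi\ge(1-\beta)x\ \text{ if }x\le\alpha.\tag5$$

### C. The Regime

Throughout, $a$, $b$ and $\sigma\in(2/3,1)$ are fixed, and
$$P_1=P,\qquad P_2=P^\sigma,\qquad\varepsilon=P_2/P_1,\qquad P\to\infty .$$
In particular $1/P_2=o(\varepsilon)$. Let $S_1,S_2$ be the values of $s_1,s_2$ at $(p_1,p_2)=(P_1,P_2)$. Then $S_i=(1+o(1))P_1$ and
$$\lambda:=\log\frac{S_2}{S_1}=(1+o(1))\frac{1-\gamma}\beta\,\varepsilon .$$
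We measure the sum rate of a pair by its *deficit*
$$\Delta=\kappa\log S_1+\log S_2-2(1+\kappa)(R_1+R_2).$$

## III. Results

### A. General Result: Fisher Information Against Common Rate

**Definition 1.** Let $k\ge3$. A random variable $T$ has *order $k$* if $\mathbb Ee^{cT^2}<\infty$ for some $c>0$, and its moments of degree less than $k$ are those of a centered Gaussian. A *pair of order $k$* consists of independent $V,W$ of order $k$, where $\mathbb EW^2=1$ and $V$ has finite Fisher information $J(V)$. For such a pair, put
$$I_0(V,W)=\min\{I(W;V+aW),\ I(W;bV+W)\}>0 .$$

**Proposition 1.** Fix $d>0$. Uniformly over $(R_1,R_2)\in\mathcal R_G$,
$$\Delta\le\frac{1-\beta}\beta\,\frac d{P_2}\quad\Longrightarrow\quad R_2\le\tfrac12\log(1+\alpha d)+o(1).$$

**Proposition 2.** Fix a pair $(V,W)$ of order $k$, where $k(1-\sigma)>\sigma$. Then $\mathcal R_{HK}$ contains rate pairs with $R_1\to\infty$,
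$$\Delta\le\frac{1-\beta}\beta\,\frac{J(V)+o(1)}{P_2},\qquad R_2\ge I_0(V,W)-o(1).$$

For Gaussian $V$ and $W$ we have $I_0=\frac12\log(1+\alpha J(V))$, so the two propositions match. Any pair with a larger $I_0$ leads out of $\mathcal R_G$.

### B. Capacity Region Result

**Theorem 1.** Let $0<|a|,|b|<1$ and $2/3<\sigma<1$. There is $c>0$ such that, for all sufficiently large $P$, some $(R_1,R_2)\in\mathcal R_{HK}$ has $R_1,R_2>c/P_2$ and
$$(R_1-c/P_2,\ R_2-c/P_2)\notin\mathcal R_G .$$
In particular, $\mathcal R_G$ is strictly smaller than the capacity region.

### C. Sum-Capacity Result

Let $a_0\approx0.2956$ be the real root of $u^3+u^2+3u=1$.

**Theorem 2.** Let $a_0<|a|=|b|<1$ and $2/3<\sigma<4/5$. Then
$$\liminf_{P\to\infty}P\,(C_{HK}-C_G)\ \ge\ \frac{(1-\alpha)(1-\alpha^2)}{8\alpha^3}\Big(1+\frac{1-\alpha}{\log(1/\alpha)}\Big)>0 .$$

*Reading the results.* Take $a=b=1/2$, $P_1=n^4$ and $P_2=n^3$. For all large $n$, the sum capacity exceeds every Gaussian HK sum rate by at least $8/n^4$ nats. By [8], the normalized HK region of any multi-letter extension with Gaussian vector inputs equals $\mathcal R_G$. Both theorems therefore hold against those schemes too. The value $a_0^2\approx0.087$ is the high-SNR threshold found by Mehanna, Marcos and Jindal [13], above which asymmetric Gaussian power splits beat symmetric ones.

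## IV. Hermite Coding: Formalities

As in [1], $g_v$ is the centered Gaussian density of variance $v$, and $H_j^{[v]}$ are the orthonormal Hermite polynomials of $L_2(g_v)$. The first lemma says that a strong Gaussian layer hides a variable of order $k$. It is a non-infinitesimal form of the contraction in [1, Thm. 2].

**Lemma 1.** Let $T$ have order $k$ and variance $v$, and let $N\sim g_1$ be independent of $T$. Then $D(N+\sqrt\nu\,T\,\|\,g_{1+\nu v})=O(\nu^k)$ as $\nu\to0$.

The next two lemmas supply the pairs used in Theorems 1 and 2.

**Lemma 2.** For every $k\ge3$ there is a pair of order $k$ with $I_0(V,W)>\frac12\log(1+\alpha J(V))$.

**Lemma 3.** There are pairs of order 4 with $J(V)/I_0(V,W)$ arbitrarily small.

Lemma 2 uses the opposite perturbations of [1], kept positive by Liu's device of differentiating a slightly narrower Gaussian [10]. Liu also isolated the competition between $h(V+W)-h(V)$ and $J(V)$, and found its instability for $k=3$. What is new here is Propositions 1 and 2, which place this competition where power control cannot act on it.

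The last lemma describes the rates obtained when both receivers decode the two common messages first.

**Lemma 4.** Suppose that an ensemble and a number $r$ satisfy
$$I(U_1,U_2;Y_1|Q)=I(U_1,U_2;Y_2|Q)=:M,\tag6$$
$$\max_iI(U_2;Y_i|Q)\le r\le\min_iI(U_2;Y_i|U_1,Q).\tag7$$
Put $A_i=I(X_i;Y_i|U_1,U_2,Q)$. Then $(R_1,R_2)=(M-r+A_1,\ r+A_2)$ satisfies (1), with equality in both instances of its second line.

## V. Proofs

We prove the lemmas first, then the two propositions, then the theorems.

*Proof of Lemma 1:*
Let $f$ be the density of $N+\sqrt\nu T$, so that $f(z)/g_1(z)=\mathbb E\,e^{\sqrt\nu Tz-\nu T^2/2}$. By Minkowski's inequality, the $L_2(g_1)$ norm of this function is at most $\mathbb Ee^{\nu T^2/2}$, which is finite for small $\nu$. Its $j$th Hermite coefficient is $\nu^{j/2}\mathbb ET^j/\sqrt{j!}$. The same holds for $T'\sim g_v$, for which the density of the sum is $g_{1+\nu v}\ge g_1/\sqrt{1+\nu v}$. Bounding divergence by $\chi^2$ and using Parseval's identity,
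$$D(f\|g_{1+\nu v})\le\sqrt{1+\nu v}\int\frac{(f-g_{1+\nu v})^2}{g_1}=\sqrt{1+\nu v}\,\sum_{j\ge k}\nu^j\frac{(\mathbb ET^j-\mathbb ET'^j)^2}{j!}.$$
We have $(\mathbb ET^j)^2\le\mathbb ET^{2j}\le j!\,c^{-j}\,\mathbb Ee^{cT^2}$, and likewise for $T'$. The sum is therefore $O(\nu^k)$. ∎

*Proof of Lemma 2:*
Fix $\eta\in(0,1/2)$. Let $V_0$ and $W$ be independent, with densities
$$g_k+t\,g_{k-\eta}^{(k)}\qquad\text{and}\qquad g_1-t\,g_{1-\eta}^{(k)},$$
where the superscript denotes the $k$th derivative. The ratios $L=g_{k-\eta}^{(k)}/g_k$ and $g_{1-\eta}^{(k)}/g_1$ are bounded, and so is $L'$. For small $t>0$ we thus have valid densities, and integration by parts shows that both have order $k$.

In their convolution the terms linear in $t$ cancel, leaving $g_{k+1}-t^2g_{k+1-2\eta}^{(2k)}$. No mean or variance is changed, so each entropy equals the Gaussian entropy minus a divergence. With norms taken in $L_2(g_k)$,
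$$h(V_0+W)=h(g_{k+1})-O(t^4),\qquad h(V_0)=h(g_k)-\tfrac{t^2}2\|L\|^2+O(t^3).$$
Since $V_0$ has variance $k$, the difference $J(V_0)-1/k$ is its Fisher information relative to $g_k$:
$$J(V_0)-\frac1k=\int\frac{t^2L'^2}{1+tL}\,g_k=t^2\|L'\|^2+O(t^3).$$
Consequently
$$2I(W;V_0+W)-\log(1+J(V_0))=t^2\Big(\|L\|^2-\frac k{k+1}\|L'\|^2\Big)+O(t^3).\tag8$$

As $\eta\to0$, the functions $L$ and $L'$ converge to a nonzero multiple of $H_k^{[k]}$ and to its derivative, and they are dominated by a fixed polynomial. Since $(H_k^{[k]})'=H_{k-1}^{[k]}$, we get $\|L'\|/\|L\|\to1$. Fix $\eta$ so that the bracket in (8) is positive. Then (8) is positive for small $t$.

As $t\to0$, the density of $abV_0+W$ is within a factor $1+O(t)$ of $g_{\gamma k+1}$. Hence
$$2I(W;abV_0+W)\to\log\Big(1+\frac1{\gamma k}\Big)>\log\Big(1+\frac1k\Big)=\lim_{t\to0}\log(1+J(V_0)).$$
Take $t$ small and $V=aV_0$, so that $\alpha J(V)=J(V_0)$. ∎

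*Proof of Lemma 3:*
Let $W$ equal $\pm\rho^{-1/2}$ with probability $\rho/2$ each, and $0$ otherwise. Let $V=\frac{|a|}{2\sqrt\rho}V_0$, where $V_0$ has density $\cos^2(\pi u/2)$ on $[-1,1]$. Both variables are bounded and symmetric, so they have order 4. Since $J(V_0)=\pi^2$, we have $J(V)=4\pi^2\rho/\alpha$.

Each of $V+aW$ and $bV+W$ determines $W$ almost surely, because the three translated supports have disjoint interiors. Thus $I_0=H(W)\ge\rho\log(1/\rho)$, and $J(V)/I_0\to0$ as $\rho\to0$. ∎

*Proof of Lemma 4:*
Put $r_1=M-r$ and $r_2=r$, so that $R_i=r_i+A_i$. By (6), (7) and the chain rule, $0\le r_i\le I(U_i;Y_l|U_j,Q)$ for $\{i,j\}=\{1,2\}$ and $l=1,2$. Since $U_i$ and $Y_i$ are independent given $(X_i,U_j,Q)$,
$$I(X_i;Y_i|U_j,Q)\ge r_i+A_i,\qquad I(X_i,U_j;Y_i|U_i,Q)\ge r_j+A_i,$$
$$I(X_i,U_j;Y_i|Q)=r_1+r_2+A_i .$$
Substituting these in (1) gives the claim. ∎

*Estimates for Gaussian ensembles:*
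Let $(R_1,R_2)$ satisfy (1) for a Gaussian ensemble. The constants below do not depend on the ensemble. Put $\psi(u)=u-1-\log u\ge0$. Adding the two bounds in (2) with weights $\kappa$ and $1$, and using $\mathbb Es_i\le S_i$, gives
$$\Delta\ge\mathbb E\varphi+\kappa\,\mathbb E\psi(s_1/S_1)+\mathbb E\psi(s_2/S_2).\tag9$$
By the definition of $\Delta$,
$$2(R_1+R_2)=\log S_1+\frac{\lambda-\Delta}{1+\kappa}=\log S_2-\frac{\kappa\lambda+\Delta}{1+\kappa}.\tag{10}$$
Since $\mathbb E\log s_i\le\log S_i$, (2) also gives
$$\mathbb E\log F\ge\frac{\lambda-\Delta}{1+\kappa},\qquad\mathbb E\log\frac1G\le\frac{\kappa\lambda+\Delta}{1+\kappa}.\tag{11}$$

Next we show that a small deficit rules out power control. For fixed $\delta\in(0,1)$, let
$$\mathcal E_\delta=\{|p_2-P_2|>\delta P_2\}\cup\{s_2>(1+\delta)P_1\}.$$
We have the identity
$$\frac{1-\gamma}\beta\,(p_2-P_2)=(s_2-S_2)-(s_1-S_1).$$
So there is $c_\delta>0$ such that, for large $P$, the event $\mathcal E_\delta$ forces $|s_i/S_i-1|\ge c_\delta\varepsilon$ for some $i$. For that $i$, $\psi(s_i/S_i)\ge c_\delta^2\varepsilon^2/4$. By (9) and Markov's inequality,
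$$\Pr(\mathcal E_\delta)=O(\Delta/\varepsilon^2).\tag{12}$$

Finally, if an event $\mathcal E$ has probability at most $\omega$, then Jensen's inequality and the monotonicity of $\omega\log(1+P_2/\omega)$ give
$$\mathbb E[1_{\mathcal E}\log(1+p_2)]\le\omega\log(1+P_2/\omega).\tag{13}$$

*Proof of Proposition 1:*
The claimed bound is continuous in $d$, so it suffices to treat pairs satisfying (1) for a Gaussian ensemble. Here $\Delta=O(1/P_2)=o(\varepsilon)$, and (11) gives $\mathbb E\log(1/G)=O(\varepsilon)$. Since $\varphi\ge0$, it follows that $\mathbb E\log F\le O(\varepsilon)$. Since $\log(1/G)\ge(1-\beta)x$, it also follows that $\Pr(x>\alpha)=O(\varepsilon)$. Subtracting (10) from (4) gives
$$2R_2\le\mathbb E\log(1+\gamma xp_2)+O(\varepsilon).$$

By (12), the event $\mathcal E=\mathcal E_\delta\cup\{x>\alpha\}$ has probability $O(P^{2-3\sigma}+P^{\sigma-1})$. Both exponents are negative, so by (13) this event contributes $o(1)$ to the expectation. Outside $\mathcal E$, (5) gives $xp_2\le(1+\delta)P_2\varphi/(1-\beta)$. By Jensen's inequality and (9),
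$$2R_2\le\log\Big(1+\frac{(1+\delta)\gamma P_2\Delta}{1-\beta}\Big)+o(1)\le\log\big(1+(1+\delta)\alpha d\big)+o(1).$$
Since $\delta$ is arbitrary, the claim follows. ∎

*Proof of Proposition 2:*
We describe three states for $Q$, each using the powers $P_1,P_2$ exactly. State A is needed only for Theorem 2. Alternating between Gaussian states in which one user sends only a common message goes back to Sason [12].

- **State A** is Gaussian, with $q_1=P_1$ and $q_2=0$.
- **State B** is Gaussian, with $x=x_*$ and $y=\max\{y_*,1/(1+\alpha P_2)\}$. This is admissible for large $P$.
- **State C** has $X_1=U_1+\sqrt{P_2}\,V$ and $X_2=U_2=\sqrt{P_2}\,W$. Here $U_1$ is an independent centered Gaussian of variance $P_1-P_2\mathbb EV^2$.

In a given state, let $T_i$ be twice the right side of the second line of (1). Define the *cost* of the state as
$$e=\kappa(\log S_1-T_1)+(\log S_2-T_2).$$
Condition (6) is equivalent to $\mathbb ET_1=\mathbb ET_2$. When Lemma 4 applies, its rate pair has $\Delta=\mathbb Ee$.

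In the Gaussian states, $T_1=\log(S_1F)$ and $T_2=\log(S_2G)$, so $e=\varphi$. In state A we have $F=1$ and $G=1-(1-\beta)/(1+\beta P_1)$, whence
$$e_A=\frac{1-\beta}\beta\,\frac{1+o(1)}{P_1},\qquad T_2-T_1=\lambda+o(\varepsilon).\tag{14}$$
The function $\varphi$ is Lipschitz on $[\alpha,1]\times[0,1]$ and vanishes at $(x_*,y_*)$. So in state B,
$$e_B=O(1/P_2),\qquad T_1-T_2\to\ell:=\log\frac{F(x_*,y_*)}{G(x_*,y_*)}>0.\tag{15}$$

In state C, let $D_i$ be the divergence of $Y_i$ from the centered Gaussian of equal variance. The variables $V+aW$ and $bV+W$ have order $k$. Lemma 1, applied with $\nu=O(\varepsilon)$, gives $D_i=O(\varepsilon^k)$. This is $o(1/P_2)$ because $k(1-\sigma)>\sigma$. With $Z\sim g_1$ independent of $V$,
$$T_1=2h(Y_1)-2h(Z)=\log S_1-2D_1,$$
$$
\begin{aligned}
T_2&=2\big[h(Y_2)-h(b\sqrt{P_2}V+Z)+h(\sqrt{P_2}V+Z)-h(Z)\big]\\
&=\log S_2-2D_2-2\big[h(\sqrt{P_2}V+Z/|b|)-h(\sqrt{P_2}V+Z)\big].
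\end{aligned}
$$
By de Bruijn's identity, twice the last bracket equals $\int_1^{1/\beta}J(\sqrt{P_2}V+\sqrt uZ)\,du$. Convolution does not increase Fisher information [14], so the integrand lies between $0$ and $J(V)/P_2$. Hence
$$e_C\le\frac{1-\beta}\beta\,\frac{J(V)+o(1)}{P_2},\qquad T_2-T_1=\lambda+o(\varepsilon).\tag{16}$$

Let $\theta_A,\theta_B,\theta_C$ be the probabilities of the states. By (14)–(16), however the remaining time is divided between A and C, the linear equation (6) has a solution
$$\theta_B=(1+o(1))\lambda/\ell.\tag{17}$$

It remains to examine (7). In every state, $X_1$ has an independent Gaussian summand of variance $(1-o(1))P_1$. Reveal the rest of $X_1$ to the receiver and apply the AWGN capacity bound to $X_2$. Since $\alpha<1/\beta$, this gives
$$\max_iI(U_2;Y_i|Q)\le(1+o(1))\frac\varepsilon{2\beta}.\tag{18}$$
In state C, given $U_1$, the two outputs are equivalent to $V+aW+Z_1/\sqrt{P_2}$ and $bV+W+Z_2/\sqrt{P_2}$. Mutual information is lower semicontinuous under weak convergence, so
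$$\min_iI(U_2;Y_i|U_1,Q)\ge\theta_C\,(I_0-o(1)).\tag{19}$$

Now take $\theta_A=0$, so that $\theta_C=1-O(\varepsilon)$, and let $r$ be the left side of (19). Then (7) holds for large $P$. Lemma 4 gives a pair with $R_2\ge I_0-o(1)$ and $\Delta=\theta_Be_B+\theta_Ce_C$, which obeys the stated bound. Also $R_1\ge\theta_CI(V;\sqrt{P_2}V+Z)\to\infty$. ∎

*Proof of Theorem 1:*
Choose $k\ge3$ with $k(1-\sigma)>\sigma$, and take the pair of Lemma 2. Choose $d>J(V)$ with $\frac12\log(1+\alpha d)<I_0$. Then choose $c>0$ with
$$4(1+\kappa)c<\frac{1-\beta}\beta\,(d-J(V)).$$
Lower both rates of Proposition 2 by $c/P_2$. This raises $\Delta$ by $4(1+\kappa)c/P_2$. For large $P$, the lowered pair is positive, satisfies the deficit bound of Proposition 1, and has second coordinate at least $I_0-o(1)$. By Proposition 1, it is not in $\mathcal R_G$. ∎

*Proof of Theorem 2:*
Here $\beta=\alpha$. Since $(1+u^2)^2-4u=(u-1)(u^3+u^2+3u-1)$, the assumption $a_0<|a|<1$ gives $(1+\alpha)^4<16\alpha$.

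*Step 1: the zeros of $\varphi$.* For $(x,y)\in[0,1]^2$, put $m=xy$ and $n=x+y$. Then $2\sqrt m\le n\le1+m$, and
$$\alpha FG=\alpha n^2-(1+\alpha)mn+m^2+(1-\alpha)^2m .$$
This expression is convex in $n$. At $n=2\sqrt m$ it equals $m(1+\alpha-\sqrt m)^2\le(1+\alpha)^4/16<\alpha$. At $n=1+m$ it equals $\alpha(1-(1-\alpha)m)$. Hence $FG\le1$, with equality only at $(0,1)$ and $(1,0)$.

It follows that $\kappa=1$, $(x_*,y_*)=(1,0)$ and $\ell=2\log(1/\alpha)$. Moreover $\varphi=-\log(FG)$ is symmetric in $x$ and $y$, so (5) also gives $\varphi\ge(1-\alpha)y$ for $y\le\alpha$. Put
$$\tau=\frac{1-\alpha^2}{2\alpha\log(1/\alpha)},\qquad\text{so that}\quad\lambda/\ell=(\tau+o(1))\varepsilon .$$
Let $\Delta_{HK}$ and $\Delta_G$ be the deficits of the sum rates $C_{HK}$ and $C_G$.

*Step 2: the non-Gaussian ensemble.* Take a pair from Lemma 3. Since $\sigma<4/5$, estimate (16) holds with $k=4$. Use all three states, with $\theta_C=\varepsilon/(\alpha I_0)$ and with $\theta_B=(\tau+o(1))\varepsilon$ given by (17).

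The right side of (19) is asymptotically twice that of (18), so some $r$ satisfies (7). In state B we have $FG=1-(1-\alpha)/(1+\alpha P_2)$, so $e_B=(1+o(1))(1-\alpha)/(\alpha P_2)$. Lemma 4, (14) and (16) now give
$$P\Delta_{HK}\le\frac{1-\alpha}\alpha\Big(1+\tau+\frac{J(V)}{\alpha I_0}\Big)+o(1).$$
Since $J(V)/I_0$ can be arbitrarily small,
$$\limsup_{P\to\infty}P\Delta_{HK}\le\frac{1-\alpha}\alpha\,(1+\tau).\tag{20}$$

*Step 3: Gaussian ensembles.* We claim that
$$\liminf_{P\to\infty}P\Delta_G\ge\frac{1-\alpha}\alpha\Big(\frac{1+\alpha^2}{2\alpha^2}+\frac\tau\alpha\Big).\tag{21}$$
It suffices to consider a sequence of Gaussian ensembles and rate pairs satisfying (1) with $\Delta=O(1/P)$. Fix $0<\delta<\min\{\alpha,1/3\}$ and define
$$\mathcal A=\{x\le\delta,\ y\ge1-\delta\}\setminus\mathcal E_\delta,\qquad\mathcal B=\{y\le\delta,\ x\ge1-\delta\}\setminus\mathcal E_\delta .$$
Let $\mathcal E$ be the complement of $\mathcal A\cup\mathcal B$. By Step 1 and compactness, $\varphi$ is bounded below by a positive constant outside the two corner squares. So (9) and (12) give $\Pr(\mathcal E)=O(P^{1-2\sigma})$. Since $\sigma>2/3$, this and (13) yield
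$$\Pr(\mathcal E)=o(\varepsilon),\qquad\mathbb E[1_{\mathcal E}\log(1+p_2)]=o(\varepsilon).\tag{22}$$

We have $\log F\le0$ on $\mathcal A$ and $\log F\le\log(1/\alpha)$ everywhere. The first part of (11) therefore gives $\Pr(\mathcal B)\ge(\tau-o(1))\varepsilon$. The second part gives $\Pr(\mathcal B)=O(\varepsilon)$, because $\log(1/G)\ge(1-\alpha)x$. Thus $\Pr(\mathcal A)\to1$.

Now consider the quantity appearing in (3),
$$\Xi=\log\big((1+\alpha^2xp_2)y\big)-\frac{p_2-q_2}{\alpha s_2}.$$
By (3) and (10), $\mathbb E\,\Xi\ge-(\lambda+\Delta)/2$. For large $P$ we bound $\Xi$ on each event.

- On $\mathcal A$ we have $q_2\le1/\alpha$, so $\Xi\le(1+2\delta)\alpha^2P_2x-(1-3\delta)\varepsilon/\alpha$.
- On $\mathcal B$ we have $\Xi\le\log\big((1+2\delta)\alpha^2P_2y\big)\le(1+2\delta)\alpha^2P_2y-1$.
- On $\mathcal E$ we have $\Xi\le\log(1+p_2)$.

Also $\mathbb E[x1_{\mathcal A}+y1_{\mathcal B}]\le\mathbb E\varphi/(1-\alpha)\le\Delta/(1-\alpha)$. Combining these bounds with (22),
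$$-\frac\lambda2\le\frac{(1+2\delta)\alpha^2P_2\Delta}{1-\alpha}-\frac{(1-3\delta)\varepsilon}\alpha-\tau\varepsilon+o(\varepsilon).$$
Divide by $\varepsilon$, use $\lambda/\varepsilon\to(1-\alpha^2)/\alpha$, and then let $\delta\to0$. We obtain
$$\frac{\alpha^2}{1-\alpha}\,\liminf P\Delta\ \ge\ \frac1\alpha+\tau-\frac{1-\alpha^2}{2\alpha}=\frac{1+\alpha^2}{2\alpha}+\tau,$$
which is (21).

*Step 4: the gap.* We have $C_{HK}-C_G=(\Delta_G-\Delta_{HK})/4$. By (20) and (21),
$$\liminf_{P\to\infty}P\,(C_{HK}-C_G)\ge\frac{1-\alpha}{4\alpha}\Big(\frac{1-\alpha^2}{2\alpha^2}+\frac{(1-\alpha)\tau}\alpha\Big).$$
Substituting the value of $\tau$ gives the stated constant. ∎

## VI. Discussion

Opposite Hermite perturbations were introduced in [1] to beat iid Gaussian inputs with interference treated as noise. Placed under a Gaussian common layer, they beat every Gaussian HK scheme. The sparse input of Lemma 3 shows the reason most plainly. A Gaussian scheme can imitate it only by bursts of power at times known to the receivers, which costs order $\varepsilon^2$. When the burst times are part of the message, the outputs remain Gaussian up to a divergence of order $\varepsilon^4$.

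The results have three limitations. The gains proved are small and vanish as $P$ grows, and we have not computed how large $P$ must be. The argument needs unequal powers and two nonzero weak cross gains, so it does not settle the equal-power channel of [1], the mixed regime, or the Z-channel of [10]. Finally, our ensembles lie within the single-letter HK scheme. That scheme is suboptimal for some discrete channels [15], and we do not decide whether it achieves the capacity of the Gaussian IC with unrestricted inputs.

## References

[1] E. Abbe and L. Zheng, "A coordinate system for Gaussian networks," arXiv:1002.2271; *IEEE Trans. Inf. Theory*, 2012.

[2] T. S. Han and K. Kobayashi, "A new achievable rate region for the interference channel," *IEEE Trans. Inf. Theory*, 1981.

[3] H.-F. Chong, M. Motani, H. K. Garg and H. El Gamal, "On the Han–Kobayashi region for the interference channel," *IEEE Trans. Inf. Theory*, 2008.

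[4] A. El Gamal and Y.-H. Kim, *Network Information Theory*, Cambridge University Press, 2011.

[5] H. Sato, "The capacity of the Gaussian interference channel under strong interference," *IEEE Trans. Inf. Theory*, 1981.

[6] V. S. Annapureddy and V. V. Veeravalli; A. S. Motahari and A. K. Khandani; X. Shang, G. Kramer and B. Chen: three independent papers in *IEEE Trans. Inf. Theory*, vol. 55, 2009.

[7] R. Etkin, D. Tse and H. Wang, "Gaussian interference channel capacity to within one bit," *IEEE Trans. Inf. Theory*, 2008.

[8] C. Nair and D. Ng, "Invariance of the Han–Kobayashi region with respect to temporally-correlated Gaussian inputs," *IEEE Trans. Inf. Theory*, 2019.

[9] A. Dytso, D. Tuninetti and N. Devroye, "Interference as noise: Friend or foe?" *IEEE Trans. Inf. Theory*, 2016.

[10] J. Liu, "Stability of the Gaussian stationary point in the Han–Kobayashi region for Z-interference channels," arXiv:2209.00163.

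[11] A. K. Khandani, arXiv:2011.12981, arXiv:2012.07820 and arXiv:2501.14941.

[12] I. Sason, "On achievable rate regions for the Gaussian interference channel," *IEEE Trans. Inf. Theory*, 2004.

[13] O. Mehanna, J. Marcos and N. Jindal, "On achievable rates of the two-user symmetric Gaussian interference channel," arXiv:1010.2437.

[14] A. J. Stam, "Some inequalities satisfied by the quantities of information of Fisher and Shannon," *Information and Control*, 1959.

[15] C. Nair, L. Xia and M. Yazdanpanah, "Sub-optimality of Han–Kobayashi achievable region for interference channels," *Proc. IEEE ISIT*, 2015.
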